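# On the Absence of Magnetic Long-Range Order in Stacked and Weakly Anisotropic Quantum Films

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mermin–Wagner theorem for Heisenberg, Hubbard, Kondo-lattice and periodic Anderson films requires finite thickness, a continuous symmetry, and couplings with a finite second moment. For SU(2)-invariant films we show that all three requirements may be violated by a weak perturbation. Infinitely many films may be coupled, and anisotropies or long-range tails may be added, provided one discrete spin rotation survives. At each positive temperature the layer magnetization then remains at most linear in the field. The ordering temperature vanishes at least as fast as the inverse square root of the logarithm of the perturbation.

# 1 Introduction

## 1.1 Outline

This chapter reviews earlier work and states the result. Chapter 2 collects trace inequalities and Ward identities. Chapter 3 shows that a single film barely responds to a slowly varying SU(2) gauge field. Chapter 4 uses this in a cluster expansion which proves the theorem.

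## 1.2 Earlier work

Extending the argument of Mermin and Wagner, Gelfert [1] proved that the magnetization of layer $l$ in a film of $d$ layers obeys

$$M_l^2\le \frac{\xi\,\beta d}{\ln\left(1+\xi_1k_0^2/|B_0M|\right)} .$$

The bound is void for $d=\infty$, and weakly coupled layers are treated in [1] only within the Tyablikov approximation. Complex rotations give power-law bounds for single films [2–4].

These arguments use only a U(1) subgroup. They therefore apply equally to planar magnets, whose low-temperature phase is expected to order under any interlayer coupling. For SU(2) magnets, approximate theories and simulations instead predict $T_c\sim J/\ln(J/J')$ at interlayer coupling $J'$ [5].

For the *classical* planar Heisenberg model, exponential decay at all temperatures was proved in 2026 [6–8]. Pei [9] showed that it survives diagonal exchange anisotropy of size $e^{-C(1+\beta^2)}$. These proofs rest on correlation inequalities and sign clusters, which are unavailable for frustrated quantum spins or doped electrons. We know of no corresponding quantum theorem in the literature.

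Two ideas below come from that work. One is to suppress the twist response by rotations about two non-commuting axes [6]. The other is to treat anisotropy as a bounded perturbation at one scale [9]. We also use quantum belief propagation [10], a replacement of currents in the spirit of Varadhan's non-gradient method [11], and a smooth interpolation of lattice gauge fields as in [12].

## 1.3 Film Hamiltonians and the main result

A *site* $x$ is a whole column of a film, consisting of the $d$ atoms above one point of $\mathbb Z^2$. There may be any number of films. Each site has a finite-dimensional state space carrying a representation of SU(2). All operators are even in the fermions.

On an arbitrary finite set of sites, let

$$H=H_0+V+W,\qquad H_0=\sum_xh_x+\sum_eh_e .$$

The bonds $e$ join sites of the same film at distance at most $r_0$, and every term of $H_0$ is SU(2) invariant. Under rotation of one endpoint alone, $h_e$ is assumed to contain only the spins $0,\frac12,1$. This holds for hopping and exchange terms. Put

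$$\mathcal J=\max_e\|h_e\|,\qquad \kappa=\max(1,\beta\mathcal J).$$

The four models of [1] with finite-range couplings are included, with $\mathcal J$ of order $d$ times the hopping or exchange energy. The terms $h_x$ are unrestricted, so the Hubbard repulsion, Kondo coupling, hybridization and chemical potential are arbitrary. Translation invariance is not assumed.

The perturbations $V$ and $W$ are sums of Hermitian terms acting on one or two sites, at any distance and in any films. Write $\|V\|_*=\sup_x\sum_{X\ni x}\|V_X\|$. Each term of $V$ is invariant under one fixed spin rotation $\mathcal R$, while $W$ is arbitrary.

**Theorem.** *There is a constant $C$, depending only on $r_0$, with the following property. Let $\varepsilon_0=e^{-C\kappa^2}$ and suppose $\beta\|V\|_*\le\varepsilon_0$. Then every observable $O$ at one site satisfies*

$$|\langle O-\mathcal RO\rangle|\le C\|O\|\,\beta\|W\|_*/\varepsilon_0 .\tag{1}$$

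*If $W=0$, $\mathcal RO_x=-O_x$, and all $\|O_y\|\le1$, then*

$$\sum_y|\langle O_xO_y\rangle|\le C/\varepsilon_0 .\tag{2}$$

Take $W$ to be a uniform or staggered Zeeman term along $z$, and $\mathcal R$ a half-turn about a perpendicular axis. Then (1) gives $|M_l|\le\mathrm{const}\cdot|B_0|$, uniformly in the volume and the number of films. For small $\|V\|_*/\mathcal J$, there is consequently no spontaneous magnetization when

$$k_BT\ge \frac{C\mathcal J}{\sqrt{\ln(\mathcal J/\|V\|_*)}} .\tag{3}$$

Admissible $V$ include exchange or hopping between films, XYZ and single-ion anisotropies, and exchange tails $|x|^{-s}$ with any $s>2$.

# 2 Trace Inequalities and Ward Identities

From now on the temperature is absorbed into $H$, and $(\alpha,\beta,\gamma)$ denotes a cyclic permutation of the spin indices. Constants $C,c$ may change from line to line. We write $B\circ B'=\frac12(BB'+B'B)$.

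## 2.1 Insertions and their cost

Let $K$ be an operator, not necessarily Hermitian. Hölder's inequality and $\|e^{-sK}\|_{1/s}\le\|e^{-s\operatorname{Re}K}\|_{1/s}$ [13, §IX.3] give

$$\left|\operatorname{Tr}e^{-(1-s_m)K}B_m\cdots e^{-(s_2-s_1)K}B_1e^{-s_1K}\right|\le\prod_i\|B_i\|\ \operatorname{Tr}e^{-\operatorname{Re}K}.\tag{4}$$

We say that $B_i$ is *inserted* at time $s_i$. If no time is specified, it is integrated over $[0,1]$ with time ordering.

The integrated trace divided by $Z=\operatorname{Tr}e^{-K}$ is written $[B_1;\dots;B_m]$. For Hermitian $K$, $[B;B']$ is the Bogoliubov inner product on Hermitian operators, and $[B;B]\le\langle B^2\rangle$.

Fix a region $\Omega$, and let $K_\Omega$ be the Hermitian sum of the terms touching it. We need three notions.

* An *environment* consists of an operator $K_{\rm out}$ and some insertions, all supported outside $\Omega$. The trace is formed with $K=K_\Omega+K_{\rm out}$.
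* A *move* adds an operator $U$ to $K$ and makes insertions $B_i$, all supported in $\Omega$. Its weight is $\Gamma(U)\prod\|B_i\|$, where
$$\Gamma(U)=\sup_{K_{\rm out}\text{ Hermitian}}\frac{\operatorname{Tr}e^{-K-\operatorname{Re}U}}{\operatorname{Tr}e^{-K}}.$$
* An operation has *cost* at most $\delta$ if it equals, in all environments at once, a complex linear combination or integral of moves of total weight at most $\delta$.

**Product rule.** Consider operations of costs $\delta_i$ in disjoint regions, no two of which are touched by one term of the Hermitian operator $K$. Apply them to a trace with insertions $O_j$ outside these regions. The result is bounded by

$$\prod_i\delta_i\prod_j\|O_j\|\ \operatorname{Tr}e^{-K}.\tag{5}$$

To see this, replace the operations by moves one at a time, apply (4), and then remove the operators $\operatorname{Re}U_i$ one at a time.

## 2.2 Filtered spin currents

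Define the rotation generators

$$\mathcal L^\alpha_xB=-i[S_x^\alpha,B],\qquad \mathcal L^\alpha_f=\sum_xf(x)\mathcal L^\alpha_x,\qquad \mathcal L^\alpha=\sum_x\mathcal L_x^\alpha .$$

Then $[\mathcal L^\alpha,\mathcal L^\beta]=\mathcal L^\gamma$. For an oriented bond $e=(p,q)$, put $e_\mu=(q-p)_\mu$ and $df(e)=f(q)-f(p)$. The spin current is

$$J^\alpha_e=-\mathcal L^\alpha_qh_e,\qquad J^\alpha(b)=\sum_eb(e)J_e^\alpha,$$

so that $\mathcal L_f^\alpha H_0=-J^\alpha(df)$. By Bernstein's inequality, all repeated derivatives of $h_e$ under $\mathcal L_q$ have norm at most $\kappa$.

Let $L$ be a large integer with $\ln L\ge\kappa^2$, and put $r=(\ln L)^2$. Estimates $o(1)$ refer to $L\to\infty$ and are uniform in such $\kappa$.

A *filter* is a function $\psi$, analytic for $|\operatorname{Im}\omega|\le2$, with $|\psi(\omega)|\le C/(1+|\omega|)$ there. Let $H_e$ consist of the terms of $H_0$ within distance $r$ of $e$, and define

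$$\psi J_e:=\psi(\operatorname{ad}H_e)J_e=\int k(u)\,e^{iuH_e}J_ee^{-iuH_e}\,du .$$

Plancherel's theorem on the boundary of the strip gives $\int|k(u)|e^{|u|}du\le C$.

We use the Lieb–Robinson bound [14]. For bond operators $B,B'$ at distance $D$, whatever the on-site terms,

$$\|[e^{iuH_e}Be^{-iuH_e},B']\|\le C\|B\|\|B'\|\min(1,e^{C\kappa|u|-cD}).$$

Suppose $K$ agrees with $H_0$ on all terms touching the $r$-neighbourhood of $e$. Then

$$\|[K-H_e,\psi J_e]\|\le C\kappa^2re^{-cr/\kappa}.$$

For Hermitian $K$, the same bound holds for $\|\psi J_e-\psi(\operatorname{ad}K)J_e\|$. These errors are smaller than every power of $1/L$. We write $\doteq$ for equality up to terms of such cost.

Our two basic filtered currents are

$$\tilde J_e=\chi J_e,\qquad Y_e=(\Phi\chi)J_e,\qquad \chi(\omega)=e^{-\omega^2},\quad\Phi(\omega)=\frac{\tanh(\omega/2)}{\omega/2}.$$

They are Hermitian and transform as vectors under global rotations.

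**Ward identity.** For $\psi=\chi$ or $\Phi\chi$, put $\psi_0=(\psi-1)/\omega$ and

$$\mathcal L_f^\psi=\mathcal L_f+\sum_edf(e)\,[\psi_0J_e,\,\cdot\,].$$

We denote these two derivations by $\tilde{\mathcal L}_f$ and $\hat{\mathcal L}_f$. If $K$ agrees with $H_0$ near the support of $f$, then $\mathcal L_f^\psi K\doteq-\psi J(df)$. The trace of a commutator vanishes, so

$$[\psi J(df);\vec B]\doteq-[\mathcal L^\psi_f\vec B],\qquad [\psi J_e-J_e;\vec B]\doteq-\big[[\psi_0J_e,\vec B]\big].\tag{6}$$

Here derivations act on the list $\vec B$ by the Leibniz rule.

On an operator near which $f$ is constant, both derivations reduce to $f\mathcal L$. Differentiating the integral for $\psi J_e$ also gives a norm bound. Up to three generators applied to a filtered current have norm at most $r^C\prod_i(|f_i(p)|+\|df_i\|_\infty)$.

**Time identity.** Let $B$ be arbitrary, and let all other insertions lie outside the $r$-neighbourhood of $e$. Then

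$$\text{inserting }Y_e\circ B\text{ at time }t\ \doteq\ \text{inserting }B\text{ at time }t\text{ and }\tilde J_e\text{ at an integrated time}.\tag{7}$$

For the proof, set

$$G(s)=(\phi_s\chi)J_e,\qquad \phi_s(\omega)=\frac1\omega\left(\frac{2e^{-s\omega}}{1+e^{-\omega}}-1\right).$$

Then $G'+[H_e,G]=-\tilde J_e$ and $G(0)=-G(1)=Y_e/2$. Insert $G(s)$ at time $t+s$ modulo 1, and integrate the derivative of the trace over $0\le s\le1$. This gives (7).

The proofs of (6) and (7) are algebraic, so they hold in non-Hermitian environments too. They have three consequences.

1. The operators
$$n^\gamma(f,e)=Y^\alpha(df)\circ Y_e^\beta+\tilde{\mathcal L}_f^\alpha Y_e^\beta,\qquad P_e^\gamma=Y_e^\gamma-J_e^\gamma$$
are *null*. This means that their insertion is $\doteq0$ if $K$ agrees with $H_0$, and there is no other insertion, within distance $2r$ of $e$ and the support of $f$.
2. A factor $Y_e$ can be *split off* from a product if it is far from the other factor and from all other insertions. Thus $[Y_eB;\vec B]\doteq[Y_e;B;\vec B]$.
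3. We have the integration-by-parts formula
$$\langle Y^\alpha(df)\circ B\rangle\doteq-\langle\tilde{\mathcal L}^\alpha_fB\rangle.\tag{8}$$

## 2.3 Three a priori bounds

In this section $K$ is Hermitian and agrees with $H_0$ on a disc of radius $2L^{1/4}$. All operators lie within distance $L^{1/8}$ of its centre.

**The Koma–Tasaki bound** [3] takes the form

$$|\langle\mathcal L^\alpha B\rangle|\le C\|B\|L^{-c/\kappa}.\tag{9}$$

Indeed, choose a logarithmic cutoff $f$, equal to 1 on the support of $B$, with $\|df\|_2^2\le C/\ln L$. The Hermitian part of $e^{\pm iy\mathcal L_f}K$ differs from $K$ by at most $C\kappa y^2/\ln L$. By (4), the $4\pi$-periodic function $z\mapsto\langle e^{z\mathcal L^\alpha}B\rangle$ is bounded by $\|B\|e^{C\kappa y^2/\ln L}$ on $\operatorname{Im}z=\pm y$. Taking $y=c\ln L/\kappa$ and estimating its non-constant Fourier coefficients gives (9).

Note that $r^CL^{-c/\kappa}=o(1)$.

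**Exponential moments.** Say that a Hermitian operator $B$ has *size* $m$ if $\operatorname{Tr}e^{-K+tB}\le CZ$ for $|t|\le1/m$. Sizes add, by convexity of $\ln\operatorname{Tr}\exp$. Cauchy's estimate and (4) give $[B;B]\le Cm^2$.

Let $f,w$ be bounded functions supported in a disc of radius $C\ell$, with $|df|,|dw|\le C/\ell$. Then

$$J^\alpha(df)\text{ has size }C\sqrt\kappa,\qquad J^\gamma(w\,dx_\mu/\ell)\text{ has size }C\kappa,\tag{10}$$

where $(w\,dx_\mu)(e)=w(p)e_\mu$.

The first statement follows from $e^{t\mathcal L_f}K=K-tJ(df)+O(\kappa t^2)$.

For the second, choose $f=x_\mu/\ell$ near the support of $w$, and define $\theta$ by $\sin\theta=t_1w$ for small $t_1$. The average of the two unitarily equivalent operators $e^{\pm\mathcal L^\alpha_\theta}e^{\pm t_2\mathcal L^\beta_f}K$ is

$$K-t_1t_2J^\gamma(w\,dx_\mu/\ell)+O\big(\kappa(t_1^2+t_2^2)\big).$$

Apply convexity with $|t_1|,|t_2|\le c/\sqrt\kappa$.

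**Moments of filtered currents.** Let $F=Y(b)$ and $G=Y(b')$, where $J(b)$ and $J(b')$ have sizes $m,m'\ge1$. For Hermitian $B$,

$$\langle F^2\rangle\le Cm^2,\qquad\langle(F\circ G)^2\rangle\le C(mm')^2,\qquad|\langle F\circ(G\circ B)\rangle|\le Cmm'\langle B^2\rangle^{1/2},\tag{11}$$

up to negligible errors.

To prove this, put $\rho=e^{-K}/Z$. We have $\|e^{-(K-zJ(b))/4}\|_4^4\le CZ$ for $|z|\le1/m$. Cauchy's estimate therefore gives

$$\|D\|_4\le Cm,\qquad D=\int_0^{1/4}\rho^uJ(b)\rho^{1/4-u}\,du .$$

Replace $F$ by $(\Phi\chi)(\operatorname{ad}K)J(b)$. For $|s|\le1$, the operator $\rho^sF\rho^{1/4-s}$ is obtained from $D$ by applying the Schwartz function

$$\Phi(\omega)\chi(\omega)\,e^{-s\omega}\,\frac{\omega}{1-e^{-\omega/4}}$$

of $\operatorname{ad}K$. It is thus an integral of unitary conjugates of $D$, and $\|\rho^sF\rho^{1/4-s}\|_4\le Cm$.

Hölder's inequality now gives (11). For the last estimate, write each term of $G\circ(F\circ\rho)$ as $\rho^{1/2}$ times two such factors.

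# 3 Response of a Film to a Slowly Varying Twist

Measure lengths in units of $L$, so that site $x$ lies at $x/L$. Let $T^\alpha$ be the basis of $su(2)$ corresponding to $\mathcal L^\alpha$.

For an $su(2)$-valued one-form $A$, define $H(A)$ by rotating the endpoint $q$ in each $h_e$ with the parallel transport of $A$ along $e$. Rotating the sites by a smooth field $g$ then takes $H(A)$ to $H(A^g)$, where

$$A^g=gAg^{-1}+dg\,g^{-1}.$$

Let $\Omega$ be the disc of radius 4, and let $K_\Omega$ consist of the terms of $H(A)$ touching it.

**Proposition.** *Given $m_0$ and $\delta>0$, there is $C_1$ such that the following holds for $\ln L\ge C_1\kappa^2$. Let $A,a$ have $C^2$ norms at most $m_0$, with $a$ supported in the disc of radius 2. Then the difference between the traces with $A+a$ and with $A$ is an operation of cost at most $\delta$.*

Until Section 3.5 we assume only that $A,a$ are bounded in $C^1$, and that $a$ is supported in the disc of radius 3. Constants may depend on that bound. Write

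$$a_e=L^{-1}\sum_\mu a_\mu(p/L)e_\mu,\qquad J(a)=\sum_ea_e\cdot J_e .$$

## 3.1 Choice of operators

Take a large fixed $b$ and introduce the scales

$$\ell_k=10^kr^b\quad(1\le k\le N),\qquad N=\lfloor(\ln L)/b\rfloor,\qquad\ell=\ell_N .$$

The exponents in our errors do not depend on $b$. We can therefore arrange that $r^C/\ell_1=o(1)$ and $\ell^CL^{-1/2}=o(1)$.

For each $k$ and spatial direction $\mu$, choose rescalings $f,g$ of fixed smooth functions with the following properties.

* The function $f(x)$ equals $x_\mu$ for $|x|\le2\ell_k$ and vanishes for $|x|\ge3\ell_k$.
* The function $g$ is even, is supported in $|x|\le\ell_k$, and is normalized by $\sum_xg(x)=1$.

Their convolution $\mathcal C$ equals $x_\mu$ for $|x|\le\ell_k$ and vanishes for $|x|\ge4\ell_k$. Hence

$$F_e(x)=\mathcal C(x-q)-\mathcal C(x-p)$$

equals $-e_\mu$ near $e$. Define the null operator

$$X_{k,e}^{\mu\gamma}=n^\gamma(F_e,e)+e_\mu P_e^\gamma=Y^\alpha(dF_e)\,Y_e^\beta-e_\mu J_e^\gamma .\tag{12}$$

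The two factors in its first term lie far apart. Put

$$X_k=\sum_{e,\mu,\gamma}L^{-1}a_\mu^\gamma(p/L)X^{\mu\gamma}_{k,e}=Q_k-J(a),\qquad X=\frac1N\sum_kX_k .$$

In the background $A$, we conjugate each summand of $X$ by the rotations $\exp(A(p/L)\cdot(x-p)/L)$ of the sites near $e$. Within distance $C\ell$ of $e$, this conjugation takes $H_0$ to $H(A)$ up to $O(\ell^CL^{-2})$.

Each summand has norm at most $\ell^C/L$. By Duhamel's formula and nullity, its cost is $O(\ell^CL^{-3})$. There are $O(L^2)$ summands, so

$$\text{the insertion of }X\text{ has cost }o(1).\tag{13}$$

## 3.2 An exponential moment of the corrected current

Let $K_t$ be the Hamiltonian with field $A+ta$ and any Hermitian $K_{\rm out}$. Define the corrected current $I=-\dot K_0+X$. We shall prove

$$\ln\operatorname{Tr}e^{-K_0+I}\le\ln\operatorname{Tr}e^{-K_1}+\eta,\qquad\eta=\frac{C\kappa^2}{\ln L}+o(1).\tag{14}$$

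Interpolate with $\Psi(s)=\ln\operatorname{Tr}\exp(-K_{1-s}+sI)$. In the corresponding Gibbs state,

$$\Psi'(s)=\langle X\rangle+(1-s)\mathcal K+o(1),\qquad\mathcal K=\sum_e\langle(a_e\cdot\mathcal L_q)^2h_e\rangle=O(\kappa).$$

The interpolating Hamiltonian is $K_0-J(a)-sX$, up to $O(\ell^CL^{-2})$ per bond.

For each summand of $X$, expand about the Hamiltonian in which the terms indexed by bonds within $20\ell$ of $e$ are reset to the conjugated $H_0$. The zeroth order vanishes by nullity. The second order is $O(\ell^CL^{-3})$. Summing the first orders gives

$$\Psi'(s)=\{X,J(a)\}+s\{X,X\}+(1-s)\mathcal K+o(1).\tag{15}$$

Here, for sums indexed by bonds,

$$\{U,U'\}=\sum_{\operatorname{dist}(e,e')\le20\ell}[U_e;U'_{e'}].$$

In these sums we may drop the conjugations, and treat $a$ as constant over distances $C\ell$, at total error $o(1)$.

Each bracket involves operators near one point. Resetting the Hamiltonian to $H_0$ within distance $2L^{1/4}$ of that point changes it by $O(\ell^CL^{-1/2})$ in norm. Chapter 2 therefore applies to every bracket, again at total error $o(1)$.

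The next two sections establish

$$\{X_k,J(a)\}=-\mathcal K+o(1),\qquad\{X_k,Q_{k'}\}=o(1)\quad(k<k'),\qquad\{X_k,X_k\}\le C\kappa^2.\tag{16}$$

The first two statements give $\{X_k,X_{k'}\}=\mathcal K+o(1)$ for $k\ne k'$. Hence

$$\{X,X\}\le\mathcal K+C\kappa^2/N+o(1).$$

The terms $\mathcal K$ cancel in (15), and integration over $s$ proves (14).

## 3.3 Terms with different scales

Let $\vec B$ be either one current, or two filtered currents more than $9\ell_k$ apart. In $[X_{k,e}^{\mu\gamma};\vec B]$, at least one factor of each product in (12) is far from everything else. Split it off and apply (6):

$$[X^{\mu\gamma}_{k,e};\vec B]\doteq e_\mu[P_e^\gamma;\vec B]-[Y_e^\beta;\hat{\mathcal L}^\alpha_{F_e}\vec B].$$

Sum over $e$ and use (6) again. With $\hat{\mathcal L}_x$ denoting the generator for the indicator function of $x$, the result is

$$\big[(\mathcal L^\gamma_{x_\mu}-\hat{\mathcal L}^\gamma_{x_\mu})\vec B\big]+\sum_{x,y}\mathcal C(x-y)\big[\hat{\mathcal L}_y^\beta\hat{\mathcal L}_x^\alpha\vec B\big].$$

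If the two derivatives act on different members of $\vec B$, then $\mathcal C(x-y)=0$. If they act on the same member, then $\mathcal C(x-y)=x_\mu-y_\mu$. Since $[\mathcal L^\alpha,\hat{\mathcal L}^\beta_f]=\hat{\mathcal L}^\gamma_f$, we obtain

$$\sum_e[X^{\mu\gamma}_{k,e};\vec B]\doteq[\mathcal M\vec B],\qquad\mathcal M=\mathcal L^\gamma_{x_\mu}+\mathcal L^\beta\hat{\mathcal L}^\alpha_{x_\mu}-\mathcal L^\alpha\hat{\mathcal L}^\beta_{x_\mu}.\tag{17}$$

The operator $\mathcal M$ acts on one member of $\vec B$ at a time. It does not depend on the origin of $x_\mu$, so we place the origin at that member. The result has norm at most $r^C$.

First take $\vec B=J^{\gamma'}_{e'}$. The last two terms of $\mathcal M$ contribute $o(1)$ by (9). The first contributes $-e'_\mu\langle\mathcal L^\gamma_{q'}\mathcal L^{\gamma'}_{q'}h_{e'}\rangle$. Summing with the coefficients $a$ gives the first statement of (16).

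Next, $Q_{k'}$ is a sum of products $Y_{e_1}Y_{e_2}$ with coefficients $dF_{e_2}(e_1)$. For $k'>k$, the two bonds are more than $9\ell_k$ apart. At most one is near the disc carrying $X_{k,e}$, so the product can be split. Equation (17) gives

$$[\mathcal MY_{e_1};Y_{e_2}]+[Y_{e_1};\mathcal MY_{e_2}].$$

As a function of either bond, $dF_{e_2}(e_1)$ is the gradient of a finitely supported function. That function equals a bounded constant near the other bond.

Sum the first bracket over $e_2$ and the second over $e_1$. By (6), each becomes a bounded multiple of an expectation $\langle\mathcal L\mathcal MY\rangle$, which is $o(1)$ by (9). This proves the second statement of (16).

## 3.4 Terms with equal scales

Let $f_z,g_z$ be the translates of $f,g$ to $z\in\mathbb Z^2$. Since $F_e=\sum_zdg_z(e)f_z$ and $\sum_zg_z=1$, we can regroup the sum of (12) over $e$ into the null operators

$$\Xi_z=\sum_edg_z(e)\,n^\gamma(f_z,e)+P^\gamma(g_z\,dx_\mu).$$

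Brackets of distant null operators are negligible. The regrouping therefore changes $\{X_k,X_k\}$ by $o(1)$, and only pairs with $|z-z'|\le10\ell_k$ contribute. By the Schwarz inequality, it suffices to prove

$$\ell_k^2\,[\Xi_z;\Xi_z]\le C\kappa^2.\tag{18}$$

Put $u=f_z/\ell_k$ and $v=\ell_k^2g_z$. These functions are bounded and smooth on the scale $\ell_k$. We have

$$\ell_k\Xi_z=F\circ G+B+P^\gamma(v\,dx_\mu/\ell_k),$$

$$F=Y^\alpha(du),\qquad G=Y^\beta(dv),\qquad B=\tilde{\mathcal L}^\alpha_uG .$$

By (10) and (11), the first and third terms have Bogoliubov norm at most $C\kappa$. For $B$, the Leibniz rule and two applications of (8) give

$$\langle B^2\rangle\doteq-\langle F\circ(G\circ B)\rangle+\sum_edv(e)\,\langle\tilde{\mathcal L}_v^\beta\tilde{\mathcal L}^\alpha_u\tilde{\mathcal L}^\alpha_uY_e^\beta\rangle .\tag{19}$$

The first term is at most $C\kappa\langle B^2\rangle^{1/2}$ by (11).

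In the second, separate the constant part of $u$:

$$\tilde{\mathcal L}^\alpha_u\tilde{\mathcal L}^\alpha_uY^\beta_e=-u(p)^2Y^\beta_e+E_e,\qquad\|E_e\|\le r^C/\ell_k .$$

Also write $\tilde{\mathcal L}_v=v(p)\mathcal L+\tilde{\mathcal L}_{v-v(p)}$. By (9) and the norm bound on generators,

$$|\langle\tilde{\mathcal L}^\beta_vE_e\rangle|\le r^C\big(\ell_k^{-1}L^{-c/\kappa}+\ell_k^{-2}\big).$$

Since $\sum_e|dv(e)|\le C\ell_k$, these terms total $o(1)$. By (8), what remains is $\langle G\circ Y^\beta(u^2dv)\rangle$.

The current $J^\beta(u^2dv)$ is a sum of two currents of the second type in (10), plus an operator of norm $O(\kappa)$. The remaining term is therefore $O(\kappa^{3/2})$. Thus (19) gives $\langle B^2\rangle\le C\kappa^2$.

This proves (18), and with it (16) and (14).

## 3.5 Evaluation of the cost

For a Hermitian environment, write $Z(A)$ for the partition function and let $\lambda(a)=\partial_a\ln Z(A)$. Enlarge the $o(1)$ in $\eta$ so that $\eta$ also bounds the cost in (13). Convexity and (14) give

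$$\lambda(a)\le\ln Z(A+a)-\ln Z(A)+2\eta .$$

If $g$ is trivial outside the disc of radius 3 and is bounded in $C^2$, gauge invariance now implies

$$\lambda(A^g-A)\le2\eta .\tag{20}$$

Every $a$ in the Proposition is a sum of twelve averages of such differences. To see this, take

$$g=\exp\big(\phi\,(\cos\vartheta\,T^\alpha+\sin\vartheta\,T^\beta)\big),\qquad\vartheta=\vartheta_0\pm k_0x_\mu .$$

The average of $A^g-A$ over $\vartheta_0$ is

$$(1-\cos\phi)\big(\pm k_0\,dx_\mu T^\gamma-\Pi_\gamma A\big),$$

where $\Pi_\gamma$ keeps the $\gamma$ component and halves the other two.

Let $\zeta$ be a smooth cutoff equal to 1 on the support of $a$. For each choice of $\pm,\mu,\gamma$, set

$$1-\cos\phi=\zeta^2\left(\frac12\pm\frac{(a+4A)_\mu^\gamma}{2k_0}\right).$$

For large $k_0$ depending on $m_0$, this defines $\phi$ with bounded $C^2$ norm. Since $\sum_\gamma\Pi_\gamma=2$, the twelve averages add up to $a$. Applying (20) for both $a$ and $-a$ yields

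$$|\partial_a\ln Z(A)|\le24\eta .\tag{21}$$

Fix a large $t_0$, and define $\eta$ using norm bounds large enough to cover the fields $ta$ and $A+ta$ for $|t|\le t_0$. The operator $I$ is linear in $a$. Hence (14) and (21) give

$$\Gamma(-zI)\le e^{(1+24t_0)\eta}\qquad(|z|=t_0).$$

By Cauchy's formula, the insertion of $I$ is the integral of the moves $K\to K-zI$ against $dz/(2\pi iz^2)$. Consequently, inserting $-\dot K_0=I-X$ costs at most

$$t_0^{-1}e^{(1+24t_0)\eta}+\eta .$$

Finally, integrate this insertion along the segment from $A$ to $A+a$. By (21), changing the background multiplies weights by at most $e^{24\eta}$. Choosing first $t_0$ and then $C_1$ large proves the Proposition. ∎

# 4 Absence of a Magnetic Phase Transition in Stacks

## 4.1 A coarse gauge field

Choose axes so that $\mathcal R=e^{\vartheta T^3}$. Divide every film into square cells of side $L$. Place the grid so that no site lies on a side and no bond passes through a corner. Missing sites are given trivial state spaces.

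Assign an angle $u_\sigma\in\mathbb R/4\pi\mathbb Z$ to each oriented side $\sigma$. For a corner $v$, let $\phi_v\in[0,4\pi)$ represent the sum of the four angles crossed on circling $v$.

Let $\vartheta_v$ be the polar angle about $v$. Let $\zeta_v$ be a fixed smooth radial cutoff, equal to 1 near $v$ and vanishing beyond distance $1/4$ in units of $L$. Define $H(u)$ by giving each bond the transport $e^{\theta_eT^3}$, where

$$\theta_e=\sum_{\sigma\text{ crossed by }e}\pm u_\sigma-\sum_v\frac{\phi_v}{2\pi}\int_e\zeta_v\,d\vartheta_v .$$

The second term spreads the flux at each corner smoothly. Clearly $H(0)=H_0$. We need two further properties.

**(a)** Rotating a union of cells by $\mathcal R$ shifts the angles on its boundary by $\pm\vartheta$. The other angles and all $\phi_v$ are unchanged.

**(b)** Let $\Omega_\sigma$ be the disc of radius 4 about the midpoint of $\sigma$. For $\ln L\ge C(\delta)\kappa^2$, the difference between two values of $u_\sigma$ has cost at most $\delta$ in $\Omega_\sigma$, whatever the other angles.

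Property (a) follows from the definition. For (b), sum over the corners near $\Omega_\sigma$ to form the smooth field

$$A=\sum_v\frac{\phi_v}{2\pi}(1-\zeta_v)\,d\vartheta_v\,T^3 .$$

Near $\Omega_\sigma$ it has the same holonomies as $\theta$. Thus $H(u)$ is related to $H(A)$ by on-site rotations, which do not affect costs.

Changing $u_\sigma$ changes the two adjacent fluxes, with total change $0$ or $\pm4\pi$. Let $\Delta A$ be the resulting change of $A$. The new Hamiltonian is $H(A+\Delta A)$, conjugated by the same rotations and by a further rotation field $e^{\omega T^3}$.

Outside the unit disc about the midpoint of $\sigma$, this further field is smooth and satisfies $d\omega\,T^3=-\Delta A$. Its winding number is $0$ or $\pm1$.

Since SU(2) is simply connected, the field extends smoothly into the disc as an SU(2)-valued field $g$. We obtain uniform $C^3$ bounds by using one fixed contraction of the winding loop and cutting off the single-valued remainder of $\omega$.

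The field $A'=(A+\Delta A)^g$ equals $A$ outside the unit disc. The residual rotation $e^{\omega T^3}g^{-1}$ is supported inside that disc, so it drops out of every trace. The Proposition applied to $A'-A$ proves (b).

## 4.2 Proving the absence of spontaneous magnetization

Assume $\|V\|_*,\|W\|_*\le\varepsilon_0$ with $\varepsilon_0\le c/L^2$. For larger $W$, the bound (1) is trivial.

Denote the individual terms of $V$ and $W$ by $V_\tau$, and consider

$$\mathcal F(u,s)=\operatorname{Tr}O\exp\Big(-H(u)-\sum_\tau s_\tau V_\tau\Big).$$

The physical point is $u=0$, $s=1$.

Call both the sides $\sigma$ and the terms $\tau$ *links*. A side is incident to its two cells. A term is incident to all cells within distance 10 of one of its sites, in the film of that site. Each link is thus incident to at most a fixed number $n_0$ of cells.

Let $E_\sigma$ average over $u_\sigma$, and let $E_\tau$ set $s_\tau=0$. Expand $1=\prod(E+(1-E))$, and group the terms by the connected cluster $\mathcal G$ of factors $1-E$ attached to the cell of $O$:

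$$\mathcal F=\sum_{\mathcal G}\ \prod_{\mathcal G}(1-E)\prod_{\partial\mathcal G}E\ \mathcal F .\tag{22}$$

Let $\mathcal S$ consist of the cell of $O$ and the cells incident to $\mathcal G$. Then $\partial\mathcal G$ denotes the remaining links incident to $\mathcal S$. The sum is finite, since distant sides have no effect.

**Cancellation.** Suppose $\mathcal G$ contains no term of $W$. Every perturbation touching $\mathcal S$ is then either switched off, or supported in $\mathcal S$ and invariant under $\mathcal R$. All angles on the boundary of $\mathcal S$ are averaged.

By (a), the contribution of $\mathcal G$ is the same for $O$ as for $\mathcal RO$. Only clusters containing a term of $W$ contribute to $\langle O-\mathcal RO\rangle$.

**The weight of a cluster.** Let $\mathcal G$ contain $n$ sides and $j$ terms. Then $|\mathcal S|\le1+n+n_0j$.

Discard the sides whose discs $\Omega_\sigma$ meet $O$ or one of these $j$ terms. At most $C(j+1)$ sides are discarded. From the rest select at least $(n-C(j+1))/C$ sides with well-separated discs. Every perturbation touching a selected disc belongs to $\partial\mathcal G$ and is switched off.

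By (b), each selected factor $1-E_\sigma$ has cost at most $\delta$. Expand the other side operations into evaluations, of total mass at most $2^n$. Write each $1-E_\tau$ as an integral over $s_\tau$ of an insertion of $-V_\tau$. The product rule (5) bounds the contribution by

$$2^n\,\delta^{\,n/C-C(j+1)}\,\|O\|\prod_{\tau\in\mathcal G}\|V_\tau\|\ Z',$$

where $Z'$ is the largest partition function obtained by altering links incident to $\mathcal S$.

To compare $Z'$ with the physical $Z$, first switch off all terms incident to $\mathcal S$. Their total norm is at most $CL^2\varepsilon_0|\mathcal S|$. Next reset the angles to zero one at a time, each at a factor at most $1+\delta$ by (b). Finally restore the terms. This gives $Z'\le C^{|\mathcal S|}Z$.

After division by $Z$, the contribution of $\mathcal G$ is therefore at most

$$C_\delta\|O\|\prod_{\mathcal G}w,\qquad w(\sigma)=C\delta^{1/C},\qquad w(\tau)=C_\delta\|V_\tau\|.\tag{23}$$

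**Summation.** Suppose the weights of the links at each cell sum to at most $2^{-n_0-1}$. Then $\sum_{\mathcal G}\prod_{\mathcal G}w\le2$. This follows by induction on the depth of a spanning tree, because $y\mapsto\exp(2^{-n_0-1}y^{n_0})$ maps $[1,2]$ into itself.

Choose $\delta$ small, then $L$ with $\ln L\asymp C(\delta)\kappa^2$, and then $\varepsilon_0=e^{-C\kappa^2}\le c_\delta/L^2$. We can arrange that the hypothesis holds even after doubling every weight and multiplying the weights of the $W$-terms by $\varepsilon_0/\|W\|_*$.

Each contributing cluster contains a $W$-term. Their sum is thus at most $C\|O\|\,\|W\|_*/\varepsilon_0$, which proves (1).

For (2), use $O=O_xO_y$ and grow the cluster from $x$. If $y\notin\mathcal S$, the rotation in (a) reverses the sign of the contribution, which therefore vanishes. The bound (23) is unchanged.

For a given cluster there are at most $L^2|\mathcal S|\le CL^22^{|\mathcal G|}$ possible sites $y$. Summing with the doubled weights proves (2). ∎

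# 5 Summary

At every positive temperature, the absence of magnetization in an SU(2)-invariant film persists under weak perturbations. Infinite thickness alone does not produce order: the coupling between films must exceed a positive threshold. The same is true of anisotropies and long-range tails that preserve a rotation reversing the order parameter. Neither frustration nor electron filling plays a role in the proof.

The threshold $e^{-C\kappa^2}$ has the same form as the one known for the classical Heisenberg model with diagonal anisotropy [9]. Here it holds for quantum spins and electrons, and for general summable two-site perturbations.

Two limitations remain. The expected threshold is $e^{-C\kappa}$, which would remove the square root in (3), and we have not proved it. Also, the strong part of the interaction must have finite range, whereas [1] allows strong couplings of infinite range with a finite second moment.
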